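\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\X{\mathfrak{X}}
\newcommand\g{\mathfrak{g}}
\newcommand\kk{\mathfrak{k}}
\newcommand\D{\mathcal{D}}
\newcommand\K{\mathcal{K}}
\newcommand\A{\mathcal{A}}
\newcommand\OO{\mathcal{O}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Effective density on moduli spaces of representations]{Effective density of mapping class group orbits on moduli spaces of representations}
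\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact, simply connected, simple Lie group and let $M$ be a closed surface of large genus, orientable or not. We show that a representation $\pi_1(M)\to G$ with dense image can be carried, up to conjugacy, to within $\eps$ of any other such representation by a mapping class of word length $O(\log (1/\eps))$. This rate is optimal and requires no Diophantine condition. As soon as $\chi(M)\le -4$, and for every $G$, the points of the character variety with dense orbit form an open set of full measure, and the same rate holds between any two of them.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected surface of negative Euler characteristic, orientable or not, with fundamental group $\pi$. Throughout, $G$ is a compact simply connected Lie group with simple Lie algebra $\g$, for instance $\SU(n)$. We consider the {\it character variety} $\X(M)=\Hom(\pi,G)/G$. The classes of representations with dense image form an open subset $\X^\circ(M)$, which is a manifold.

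The mapping class group $\Gamma_M$, taken orientation-preserving if $M$ is orientable, acts on $\X(M)$. For orientable surfaces this action is ergodic, by Goldman \cite{go1} for $\SU(2)$ and by Pickrell and Xia \cite{px} in general. Palesi \cite{palesi} proved ergodicity for $\SU(2)$ on non-orientable surfaces with $\chi(M)\le -2$. He raised two further problems: to treat other compact groups, and to decide whether a representation with dense image has a dense orbit.

For $\SU(2)$ and orientable surfaces, the second problem had been solved by Previte and Xia \cite{prexia} (see also \cite{gt}). Its analogue for free groups was treated recently in \cite{cdm,nielsen}, and orbit closure results for character varieties of surface groups are announced in \cite{befr}. We refer to \cite{survey} for a survey. As far as we know, no {\it rate} of density has been obtained for individual orbits, even when $G=\SU(2)$.

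We determine this rate. Let $|\varphi|$ be the word length of $\varphi\in\Gamma_M$ for a finite generating set. Choose generators $x_1,\dots,x_n$ of $\pi$, realize $G$ as a group of unitary matrices, and use the Euclidean norm on matrices to set
$$d([\rho],[\rho'])=\min_{g\in G}\max_i\|\rho(x_i)-g\rho'(x_i)g^{-1}\|.$$
Every mapping class is Lipschitz for this distance. For $x\in\X^\circ(M)$, put $\Delta(x)=\min\{1,d(x,\X(M)\setminus\X^\circ(M))\}$. Our main result answers both of Palesi's problems, for the topological dynamics in large genus, in an effective form.

\begin{theorem}\label{large}
There is a number $\chi_0(G)$ with the following property. If $\chi(M)\le\chi_0(G)$, there is a constant $C$ such that for all $x,y\in\X^\circ(M)$ and all $0<\eps\le 1/2$, some $\varphi\in\Gamma_M$ satisfies
$$d(\varphi x,y)\le\eps,\qquad |\varphi|\le C\log\frac1\eps+C\log\frac1{\Delta(x)}.$$
In particular, $\Gamma_M$ acts minimally on $\X^\circ(M)$.
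\end{theorem}

We deduce it from a statement in which the genus does not depend on $G$. Let $\D(M)$ be the set of points of $\X^\circ(M)$ whose orbit is dense in $\X^\circ(M)$. A {\it handle} is an embedded one-holed torus, and a representation {\it kills} the handle if it is trivial on its fundamental group.

\begin{theorem}\label{all}
Assume that $\chi(M)\le -4$.
\begin{enumerate}
\item The set $\D(M)$ is open and has full Lebesgue measure in $\X^\circ(M)$. A point belongs to it if and only if its orbit closure contains a representation which has dense image and kills a handle.
\item There is a constant $C$, and for each compact $\K\subset\D(M)$ a constant $C_\K$, such that for all $x,y\in\K$ and all $0<\eps\le1/2$, some $\varphi\in\Gamma_M$ satisfies
\begin{equation}\label{rate}
d(\varphi x,y)\le\eps,\qquad|\varphi|\le C\log\frac1\eps+C_\K .
\end{equation}
\end{enumerate}
\end{theorem}

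If $G=\SU(2)$ and $M$ is orientable of genus at least three, then $\D(M)=\X^\circ(M)$ by \cite{prexia}, so (\ref{rate}) applies to all representations with dense image.

\begin{remark}
Neither term in Theorem \ref{large} can be improved, apart from the constant. An $\eps$-dense subset of $\X^\circ(M)$ has at least $c/\eps$ points, and balls in $\Gamma_M$ grow at most exponentially. Moreover, each generator multiplies $\Delta$ by a bounded factor.
\end{remark}

\begin{remark}
Nothing similar holds for the group $\mathrm U(1)$. There the character variety of an orientable surface is a torus, and a Liouville point has a dense orbit which fills the torus arbitrarily slowly. This is why Diophantine conditions appear in \cite{bflm}. One may also compare our theorems with the Solovay--Kitaev theorem \cite{sk}, which gives a power of $\log(1/\eps)$ for a dense subgroup of $G$ acting on $G$, and with the effective results of \cite{bz} on random diffeomorphisms, which require expansion hypotheses.
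\end{remark}

\begin{remark}\label{curves}
Fix a hyperbolic metric on $M$ and let $[\rho]\in\D(M)$. Theorem \ref{all} implies that every conjugacy class of $G$ is within $\eps$ of $\rho(\gamma)$ for some {\it simple} closed geodesic $\gamma$ of length $O(\eps^{-C})$; see Section \ref{concl-all}.
\end{remark}

\begin{remark}
We do not treat surfaces with boundary or with $\chi(M)\ge-3$, we do not compute $\chi_0(G)$, and we prove density rather than equidistribution. Some restriction on the genus is to be expected in Theorem \ref{large}, since quantum topology provides representations with infinite image and finite orbit in every genus at least two \cite{ks}.
\end{remark}

\subsection*{Summary}

Section \ref{prelim} collects facts on compact groups and handle slides. It also computes the derivative of certain Dehn twists at a representation which kills a handle. For representations with finite image, such handles were used to produce unipotent elements in \cite{gllm}.

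In Section \ref{rigid} we construct {\it rigid} representations $p$, which kill a handle and whose image is dense and algebraic. The spectral gap theorem of Bourgain--Gamburd \cite{bg} and Benoist--de Saxc\'e \cite{bds} applies to this image.

Section \ref{local} contains the main argument. The derivatives of the stabilizer of $p$ move any non-zero tangent vector close to any other, at logarithmic cost. To join two points near $p$, we push both towards $p$ until the action is almost linear, join them there, and undo the second push. In this way the arithmetic of the single point $p$ replaces any Diophantine hypothesis on the two points.

In Section \ref{global} we prove Theorem \ref{all}, using twist flows as in \cite{go1,gx} and the theorem of Pickrell and Xia on an orientable subsurface.

In Section \ref{genus} we show that in large genus orbits leave the non-dense representations at exponential speed, and accumulate on representations which kill a handle. Theorem \ref{large} follows.

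\section{Preliminaries}\label{prelim}

\subsection{Dense subgroups of compact groups}

In this section $K$ is a compact connected Lie group with simple Lie algebra $\kk$. We fix an invariant inner product on $\kk$, and write $\Sym(\kk)$ for the space of symmetric endomorphisms. The following facts are well known.

\begin{lemma}\label{subgroups}
\begin{enumerate}
\item There are proper closed subgroups $K_1,\dots,K_s$ such that every proper closed subgroup of $K$ is conjugate into some $K_i$.
\item There is a finite-dimensional orthogonal representation $V$ of $K$ such that a subgroup is dense if and only if it fixes no non-zero vector of $V$.
\item For $j\ge2$, the tuples generating a dense subgroup form a connected open subset $D_j\subset K^j$ of full measure.
\end{enumerate}
\end{lemma}

\begin{proof}
The closed subgroups of $K$ form a compact space for the Hausdorff distance. The group $K$ is isolated in it, because $D_2$ is open and non-empty \cite{field}. Every closed subgroup close enough to a given one is conjugate into it \cite{mz}. A finite subcover gives (1).

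By the Peter--Weyl theorem, each $K_i$ fixes a non-zero vector in some non-trivial irreducible representation of $K$. The sum of these representations satisfies (2).

A subalgebra of $\kk$ cannot have codimension one, since its orthogonal line would be an ideal. The complement of $D_j$ is the union of the compact semialgebraic sets $\bigcup_g gK_i^jg^{-1}$, whose codimension is at least $(j-1)\dim (K/K_i)\ge2$. This gives (3).
\end{proof}

\begin{thm}[{\cite[Theorem 1.2]{bds}}]\label{gap}
Let $S\subset K$ be a finite symmetric set containing $1$ and generating a dense subgroup. Assume that $\Ad(S)$ has algebraic entries in some basis of $\kk$. Then averaging over $S$ has norm less than $1$ on the functions of mean zero in $L^2(K)$.
\end{thm}

Applying this to the indicator functions of two balls of radius $\eta/2$, one sees that the words of length $O(\log(1/\eta))$ in $S$ are $\eta$-dense in $K$.

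\subsection{Tangent spaces and curves}

Let $\pi^+\subset\pi$ be the subgroup of orientation-preserving loops. A representation $\rho$ makes $\g$ a $\pi$-module, denoted $\g^+$ or simply $\g$. Its twist by the orientation character is denoted $\g^-$. Cocycles satisfy $u(\gamma\gamma')=u(\gamma)+\gamma\cdot u(\gamma')$. The spaces $H^1(\pi;\g^+)$ and $H^1(\pi;\g^-)$ are Poincar\'e dual, and both inject into $H^1(\pi^+;\g)$.

If $\rho$ has dense image, then $\rho(\pi^+)$ is dense too, so $H^0$ and $H^2$ vanish for both modules. Hence the spaces of cocycles and of coboundaries vary continuously with $\rho$, and
$$\dim H^1(\pi;\g^\pm)=-\chi(M)\dim G.$$
It also follows that $\X^\circ(M)$ is a manifold with tangent spaces $H^1(\pi;\g)$.

For $\gamma\in\pi^+$, let $\mathfrak f_\gamma\subset\g$ be the fixed space of $\Ad\rho(\gamma)$. Projecting $u(\gamma)$ orthogonally on $\mathfrak f_\gamma$ defines maps
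$$e_\gamma:H^1(\pi;\g^\pm)\longrightarrow\mathfrak f_\gamma .$$
If $\rho(\gamma)$ is regular, then $e_\gamma$ on $H^1(\pi;\g)$ is the differential of the conjugacy class of $\rho(\gamma)$.

Let $c$ be a two-sided simple closed curve, joined to the base point. A representation can be bent along $c$ by any element of the centralizer of $\rho(c)$; see \cite{go86} and \cite[Section 4]{palesi}. Infinitesimal bending defines a map $\iota_c:\mathfrak f_c\to H^1(\pi;\g)$, and $\iota_c\xi$ is Poincar\'e dual to the cycle $c\otimes\xi$:
\begin{equation}\label{duality}
\langle\iota_c\xi,u\rangle=\pm\langle\xi,e_cu\rangle\qquad\text{for }u\in H^1(\pi;\g^-).
\end{equation}
We have $e_c\iota_c=0$. If $c$ and $c'$ have trivial holonomy and cross exactly once, then $e_{c'}\iota_c$ is invertible. The maps $e_c$ and $\iota_c$ are defined in the same way for the group $K$ and for surfaces with boundary.

\subsection{Handle slides}\label{slides}

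Let $S_g$ be the orientable surface of genus $g$ with one boundary component, based on the boundary. Let $\Sigma$ be either $S_g$ or a closed surface. A {\it standard system} of generators of $\pi_1(\Sigma)$ consists of pairs $(a_1,b_1),\dots,(a_h,b_h)$ generating handles, and of at most two generators coming from crosscaps. The relator, or the boundary word, is the product of the $[a_i,b_i]$ and of the squares of the remaining generators. Every handle is one of the pairs of some standard system. An automorphism of $\pi_1(\Sigma)$ is {\it geometric} if it is induced by a diffeomorphism fixing the base point and the boundary, and preserving the orientation if there is one.

A {\it block} of $m$ consecutive handles spans a copy of $S_m$. Its mapping classes give geometric automorphisms which fix all the other generators. Two consecutive handles can be exchanged, up to conjugation, by
$$(a_1,b_1,a_2,b_2)\longmapsto(ca_2c^{-1},cb_2c^{-1},a_1,b_1),\qquad c=[a_1,b_1].$$

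Fix a handle $(a,b)$. Collapsing it gives a surface $\Sigma_0$, with fundamental group $\pi_0$, and
$$\pi_1(\Sigma)/\langle\!\langle a\rangle\!\rangle=\pi_0*\langle b\rangle .$$
The surface $\Sigma$ is obtained from $\Sigma_0$ by attaching a tube with core circle $a$. Dragging one foot of the tube around a loop gives, for each $w\in\pi_0^+$, a geometric automorphism $\sigma_w$, called a {\it handle slide}. It fixes the based curve $a$ and its two sides, and
\begin{equation}\label{slide}
\text{modulo }\langle\!\langle a\rangle\!\rangle,\quad\sigma_w\text{ fixes }\pi_0\text{ and sends }b\text{ to }wb.
\end{equation}
We choose slides for a finite generating set of $\pi_0^+$ and define the others as products of these. Thus $|\sigma_w|=O(|w|)$ and $\sigma_1$ is the identity. We write $b_w=\sigma_w(b)$, so that $(a,b_w)$ is again a handle. Slides play the role of the moves on a redundant generator in \cite{gelander}.

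\subsection{The action of Dehn twists at a killed handle}

Let $t$ be the Dehn twist about the boundary of the handle $(a,b)$, and let $t_w=\sigma_wt\sigma_w^{-1}$. For $g\in K$ put
$$Q(g)=2-\Ad g-\Ad g^{-1}\in\Sym(\kk).$$

\begin{lemma}\label{shear}
Let $\rho:\pi_1(\Sigma)\to K$ kill the handle $(a,b)$. Then $\rho\circ t_w=\rho$, and the map $u\mapsto u\circ t_w$ of $H^1(\pi_1(\Sigma);\kk)$ equals $1-\iota_aQ(\rho(w))e_a$.
\end{lemma}

\begin{proof}
The twist $t$ conjugates $a$ and $b$ by $c=[a,b]$ and fixes the other generators. The representation $\rho'=\rho\circ\sigma_w$ sends $a$ and $c$ to $1$, and $b$ to $\rho(w)$. So it is fixed by $t$. Put $A=\Ad\rho(w)$. A cocycle $u$ for $\rho'$ satisfies $u(c)=(1-A)u(a)$, hence $u(cac^{-1})=u(a)$ and
$$u(cbc^{-1})=u(b)+(1-A)^2u(a)=u(b)-A\,Q(\rho(w))\,u(a).$$
Bending along $a$ multiplies $\rho'(b)$ on the right. So $\iota_a\xi$ is the cocycle equal to $A\xi$ on $b$ and to $0$ on the other generators, and $u\circ t=u-\iota_aQ(\rho(w))e_au$. Since $\sigma_w$ fixes the based curve $a$ and its sides, it intertwines the maps $e_a$, $\iota_a$ of $\rho$ with those of $\rho'$.
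\end{proof}

As $e_a\iota_a=0$, the set
$$U_a=\{1+\iota_aQe_a\mid Q\in\Sym(\kk)\}$$
is a group, in which the parameters $Q$ add.

\begin{lemma}\label{sums}
The elements of a bounded subset of $\Sym(\kk)$ are sums of a bounded number of terms $\pm Q(g)$ with $g\in K$.
\end{lemma}

\begin{proof}
The adjoint representation is absolutely irreducible, so $\Ad K$ spans $\mathrm{End}(\kk)$. The elements $1-\Ad g$ span a non-zero two-sided ideal, hence all of $\mathrm{End}(\kk)$. Symmetrizing, the $Q(g)$ span $\Sym(\kk)$. Since $K$ is connected and $Q(1)=0$, the images of the differentials of $Q$ span $\Sym(\kk)$ as well. So for some $m$ the map $(g_1,\dots,g_m)\mapsto\sum Q(g_i)$ is a submersion at some point. The differences of its values cover a neighborhood of $0$, and the lemma follows.
\end{proof}

In particular, if $\rho$ has dense image, the transformations of Lemma \ref{shear} generate a dense subgroup of $U_a$. The same applies to any non-separating simple curve in a killed handle.

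\section{The construction of rigid representations}\label{rigid}

In Sections \ref{rigid} to \ref{global} we assume $\chi(M)\le-4$ and fix a handle $(a,b)$ of $M$. Collapsing it gives a surface $M_0$ with group $\pi_0$. We identify representations of $\pi_0$ with representations of $\pi$ which kill the handle.

A representation $p$ of $\pi_0$ is {\it rigid} if it has dense image and if, for both signs, every cocycle $\pi_0\to\g^\pm$ vanishing on $\ker p\cap\pi_0^+$ is a coboundary.

\begin{lemma}\label{zariski}
Let $\rho:\Pi\to G$ be a homomorphism with dense image, and let $W$ be a finite-dimensional space of cocycles $\Pi\to\g$ containing no non-zero coboundary. Then the homomorphism
$$\Pi\longrightarrow\Hom(W,\g)\rtimes G,\qquad\gamma\longmapsto\big(u\mapsto u(\gamma),\ \rho(\gamma)\big)$$
has Zariski dense image.
\end{lemma}

\begin{proof}
Let $L$ be the real Zariski closure of the image. A semialgebraic subgroup is closed, so $L$ projects onto $G$. The kernel of this projection is a $G$-invariant linear subspace of $\Hom(W,\g)$. As $\g$ is absolutely irreducible, it consists of the maps vanishing on some subspace $W'\subset W$. For $u\in W'$, evaluation at $u$ maps $L$ onto a closed subgroup of $\g\rtimes G$ which projects isomorphically to $G$. This subgroup is compact, so $u$ is bounded, and hence is a coboundary. Therefore $W'=0$.
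\end{proof}

\begin{proposition}\label{exist}
The rigid representations are dense in $\X^\circ(M_0)$. If $p$ is rigid, then $\Ad p(\pi_0)$ has algebraic entries in some basis of $\g$.
\end{proposition}

\begin{proof}
Let $\rho$ be a representation of $\pi_0$ with dense image, and let $\ell$ be the rank of $G$. The number of roots is $\ell$ times the Coxeter number, so $\ell$ divides $\dim G$. Hence both spaces $H^1(\pi_0;\g^\pm)$ have dimension $m\ell$ for the same integer $m$.

We claim that there are $\gamma_1,\dots,\gamma_m\in\pi_0^+$ with regular images such that $(e_{\gamma_1},\dots,e_{\gamma_m})$ is bijective on both spaces. Suppose that the common kernels $W^\pm$ of $e_{\gamma_1},\dots,e_{\gamma_i}$ have dimension $(m-i)\ell>0$. View them inside a complement $W$ of the coboundaries in $Z^1(\pi_0^+;\g)$. For each sign, consider the pairs $(f,g)\in\Hom(W,\g)\rtimes G$ such that $g$ is regular and
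$$f(W^\pm)+\im(\Ad g-1)=\g .$$
They form a non-empty Zariski open subset of a connected group. By Lemma \ref{zariski}, some $\gamma_{i+1}\in\pi_0^+$ is mapped into both subsets. Then $e_{\gamma_{i+1}}$ has rank $\ell$ on $W^+$ and on $W^-$, and the claim follows by induction.

The conjugacy classes of the images of $\gamma_1,\dots,\gamma_m$ are therefore local coordinates near $[\rho]$. Classes of finite order are dense. So there are representations $p$ arbitrarily close to $\rho$ for which each $p(\gamma_i)$ has finite order $n_i$, and for which the claim still holds. If a cocycle $u$ for $p$ vanishes on $\ker p\cap\pi_0^+$, then $0=u(\gamma_i^{n_i})=n_i\,e_{\gamma_i}u$ for all $i$, and $u$ is a coboundary. Thus $p$ is rigid.

Finally, if $p$ is rigid and $\Lambda=p(\pi_0)$, then $H^1(\Lambda;\g)=0$. By \cite{weil}, the conjugacy class of the inclusion is open in $\Hom(\Lambda,G)$. This real algebraic set is defined over the real algebraic numbers, so its algebraic points are dense. Hence a conjugate of $\Lambda$ consists of algebraic points of $G$.
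\end{proof}

\section{The action near a rigid representation}\label{local}

Fix a rigid representation $p$. Let $\Gamma_p\subset\Gamma_M$ be the stabilizer of its class and $E=H^1(\pi;\g)$ the tangent space there. We write $D\psi$ for the derivative at $p$ of $\psi\in\Gamma_p$.

\subsection{The linear action}

For $w\in\ker p\cap\pi_0^+$, the representation $p$ kills the handle $(a,b_w)$. Suppose that a cocycle $u:\pi\to\g^\pm$ vanishes on $a$ and on all these curves $b_w$, which include $b$. Then $u$ factors through $\pi_0$, and $u(w)=u(b_w)=0$ by (\ref{slide}). By rigidity, $u$ is a coboundary. Using (\ref{duality}), we obtain a finite set $\A$, consisting of $a$, $b$ and some of these $b_w$, such that
\begin{equation}\label{span}
\bigcap_{c\in\A}\ker e_c=0\ \text{ in }E,\qquad\sum_{c\in\A}\im\iota_c=E.
\end{equation}

Let $H$ be the group generated by the $U_c$ with $c\in\A$. We call a subset of $H$ {\it tame} if, for some $m$, each of its elements is a product of at most $m$ factors $1+\iota_cQe_c$ with $c\in\A$ and $\|Q\|\le m$.

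\begin{lemma}\label{approx}
Let $\Omega\subset H$ be tame. There is a constant $C$ such that for all $h\in\Omega$ and $0<\eta\le1/2$, some $\psi\in\Gamma_p$ satisfies $\|D\psi-h\|\le\eta$ and $|\psi|\le C\log(1/\eta)$.
\end{lemma}

\begin{proof}
By Lemma \ref{sums}, it suffices to treat the elements $1\pm\iota_cQ(g)e_c$, uniformly in $g\in G$. Each $c\in\A$ lies in a killed handle, so the argument for $c=a$ applies to all of them. By Proposition \ref{exist} and Theorem \ref{gap}, there is $w\in\pi_0^+$ of length $O(\log(1/\eta))$ with $p(w)$ within $\eta$ of $g$. The twists $t_w^{\pm1}$ have length $O(\log(1/\eta))$. By Lemma \ref{shear}, they lie in $\Gamma_p$ and give the required approximations up to $O(\eta)$.
\end{proof}

\begin{lemma}\label{transitive}
\begin{enumerate}
\item For every $v\in E\setminus\{0\}$ there are tame sets $\Omega$, contained in arbitrarily small neighborhoods of the identity, such that $\Omega v$ is a neighborhood of $v$.
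\item For every compact $L\subset E\setminus\{0\}$ there is a tame set $\Omega$ such that $L\subset\Omega v$ for all $v\in L$.
\item There are a Euclidean norm on $E$, a unit vector $v_0$ and $h_0\in H$ such that $h_0v_0=v_0/2$ and $\|h_0^{-1}\|=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $e_cv\ne0$, then $\Sym(\g)\,e_cv=\g$, so $U_cv=v+\im\iota_c$. Recall also that $e_a\iota_c$ and $e_c\iota_a$ are invertible for $c\in\A\setminus\{a\}$.

Let $v\neq0$. By (\ref{span}), $e_cv\ne0$ for some $c$. Applying an element of $U_c$ if necessary, we can arrange that $e_av\ne0$. Adding a generic vector of $\im\iota_a$, we reach a vector $v'=kv$, with $k\in H$, such that $e_cv'\ne0$ for all $c\in\A$. By (\ref{span}) again, the map
$$(Q_c)_{c\in\A}\longmapsto\prod_{c\in\A}(1+\iota_cQ_ce_c)\,v'$$
is a submersion at $0$. Conjugating by $k$ gives (1).

So the orbits of $H$ in the connected set $E\setminus\{0\}$ are open, and $H$ is transitive on it. By (1) and compactness, $L\subset\Omega_1v_1$ for a tame set $\Omega_1$ and a vector $v_1$. Then $\Omega=\Omega_1\Omega_1^{-1}$ satisfies (2).

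Fix a unit vector $\xi\in\g$. The transvections $v\mapsto v+s\langle\xi,e_cv\rangle\iota_c\xi$, for $c\in\{a,b\}$ and $s\in\R$, generate a copy of $\SL_2(\R)$ in $H$. It acts in the standard way on the plane spanned by $\iota_a\xi$ and $\iota_b\xi$, and trivially on a complement. It therefore contains a diagonalizable element with eigenvalues $1/2$, $2$ and $1$. Declaring an eigenbasis orthonormal gives (3).
\end{proof}

\subsection{The non-linear action}

\begin{proposition}\label{near}
There are a $\Gamma_M$-invariant open set $\OO_p\subset\X^\circ(M)$, containing a punctured neighborhood of $[p]$, and a constant $C$, such that the estimate (\ref{rate}) holds on every compact subset $\K$ of $\OO_p$.
\end{proposition}

\begin{proof}
Use a chart to identify a neighborhood of $[p]$ with a neighborhood of $0$ in $E$, with the norm of Lemma \ref{transitive}. In this chart the norm is comparable with $d$.

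{\it Step 1: joining two points at a small scale.} Each generator of $\Gamma_M$ lifts to a smooth self-map of $G^n$, given by words, which preserves $\Hom(\pi,G)$. A product of $m$ such maps has first and second derivatives of size $e^{O(m)}$. Compose it with a local section at $p$ and with the quotient map, which is smooth near the compact conjugacy class of $p$. We obtain a constant $A>1$ such that every $\psi\in\Gamma_p$ of length at most $m$, where $m\ge1$, satisfies
$$|\psi(z)-D\psi\,z|\le A^m|z|^2\qquad\text{for }|z|\le A^{-m}.$$

Let $L$ be the closed ball of radius $1/2$ about $v_0$. Combining this estimate with Lemmas \ref{approx} and \ref{transitive}(2), we find constants $C_1$ and $N$ with the following property. For all $v,v'\in L$ and $0<\eta\le1/2$ there is $\psi\in\Gamma_p$ with $|\psi|\le C_1\log(1/\eta)$, such that $|D\psi\,v-v'|\le\eta$ and $|\psi(z)-D\psi\,z|\le\eta^{-N}|z|^2$ for $|z|\le\eta^N$. In particular,
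\begin{equation}\label{join}
|\psi(rv)-rv'|\le3\eta r\qquad\text{whenever }0<2r\le\eta^{N+1}.
\end{equation}
We set $\theta=1/(2N+2)$.

{\it Step 2: moving towards $p$.} By Lemma \ref{transitive}(1) and (3), there is a closed ball $B\subset L$ about $v_0$ such that every $v\in B$ is sent to $v_0/2$ by some $h\in H$ with $\|h^{-1}\|<2^{1+\theta}$. By Lemma \ref{approx} and compactness, there is a finite set $F\subset\Gamma_p$ such that $\|Df^{-1}\|<2^{1+\theta}$ for all $f\in F$, and such that every $v\in B$ is sent into the interior of $\frac12B$ by some $Df$. Hence, for all small enough $r_0\le 1/2$:
\begin{itemize}
\item[(a)] if $0<r\le r_0$ and $z\in rB$, then $f(z)\in\frac r2B$ for some $f\in F$;
\item[(b)] for each $f\in F$, the map $f^{-1}$ is $2^{1+\theta}$-Lipschitz on the ball $\{|z|\le3r_0\}$.
\end{itemize}
Let $U$ be the interior of $r_0B$, and put $\OO_p=\Gamma_MU$.

The same compactness argument gives two more finite subsets of $\Gamma_p$, independent of $r_0$, which act as follows when $r_0$ is small. The first multiplies the norm of any $z$ with $0<|z|\le r_0$ by a factor between $2$ and $4$. The second sends any $z$ with $r_0\le|z|\le4r_0$ into $U$. We fix such an $r_0$. Then $\OO_p$ contains a punctured neighborhood of $[p]$.

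{\it Step 3: joining two points of $U$.} Let $x,y\in U$ and let $m$ be an integer with $3\cdot2^{-\theta m}\le1$. Put $r=2^{-m}r_0$ and $\eta=2^{-2\theta m}$, so that $2r\le\eta^{N+1}$. By (a), there are products $\varphi_x$ and $\varphi_y$ of $m$ elements of $F$ with $\varphi_xx\in rB$ and $\varphi_yy\in rB$. All the intermediate points have norm at most $2r_0$. By (\ref{join}), some $\psi$ of length $O(m)$ satisfies
$$|\psi\varphi_xx-\varphi_yy|\le3\eta r .$$

Now undo the letters of $\varphi_y$ one at a time. By induction and (b), after $i\le m$ letters the distance between the two points is at most
$$3\eta r\,2^{(1+\theta)i}\le3r_0\,2^{-\theta m}\le r_0,$$
so both points remain in the ball where (b) applies. Thus $\varphi=\varphi_y^{-1}\psi\varphi_x$ has length $O(m)$ and satisfies $|\varphi x-y|\le3r_02^{-\theta m}$. This proves (\ref{rate}), uniformly for $x,y\in U$.

Finally, a compact subset of $\OO_p$ is covered by finitely many translates of $U$. The corresponding mapping classes are Lipschitz, so they only affect the additive constant.
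\end{proof}

In particular, every orbit in $\OO_p$ is dense in $\OO_p$. It follows that two sets $\OO_p$ and $\OO_{p'}$ are disjoint or equal.

\section{Surfaces of Euler characteristic at most $-4$}\label{global}

\subsection{Representations which kill a handle}

Let $q$ be a representation of $\pi_0$ with dense image. For $g\in G$, let $q_g$ be the representation of $\pi$ which factors through $\pi_0*\langle b\rangle$, equals $q$ on $\pi_0$, and sends $b$ to $g$. By (\ref{slide}), $q_g\circ\sigma_w=q_{q(w)g}$. Hence all the classes $[q_g]$, including $[q]=[q_1]$, have the same orbit closure $Z$.

\begin{lemma}\label{pinched}
There is a rigid representation $p$ such that $[q_g]\in\OO_p$ for all $g\in G$.
\end{lemma}

\begin{proof}
Call an element of $G$ {\it generic} if its powers are dense in a maximal torus. Almost every element is generic, so we can choose $g$ such that $q(w)g$ is generic for all $w\in\pi_0^+$. The simple curves $b_w$ and $b_wa$ have image $q(w)g$ under $q_g$.

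We claim that the spaces $\im\iota_c$ of these curves span the tangent space at $[q_g]$. By (\ref{duality}), we must show that a cocycle $u:\pi\to\g^-$ annihilated by all the corresponding $e_c$ is a coboundary. Comparing $b_w$ with $b_wa$, we see that $u(a)$ is orthogonal to the fixed space of $\Ad(q(w)g)$ for all $w$. These spaces span $\g$, because the elements $q(w)g$ are dense. So $u(a)=0$, the cocycle $u$ factors through $\pi_0*\langle b\rangle$, and
\begin{equation}\label{image}
u(w)+\Ad q(w)\,u(b)\in\im\big(\Ad(q(w)g)-1\big)\qquad\text{for all }w\in\pi_0^+.
\end{equation}
The pairs $(\xi,h)$ with $hg$ regular and $\xi+\Ad h\,u(b)\notin\im(\Ad(hg)-1)$ form a non-empty Zariski open subset of $\g\rtimes G$. By Lemma \ref{zariski}, $u$ must be a coboundary on $\pi_0^+$, and hence on $\pi_0$. Subtracting a coboundary, we may assume that $u$ vanishes on $\pi_0$. Then (\ref{image}) says that $u(b)$ is orthogonal to the fixed space of every $\Ad(gq(w))$. So $u(b)=0$, and the claim is proved.

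Choose curves $c_1,\dots,c_m$ among these whose spaces $\im\iota_{c_i}$ span. Let $T$ be a maximal torus of $G$. On the open set where the image of $c_i$ is regular, bending along $c_i$ defines a smooth action $\Phi_i$ of $T$, whose orbits are tangent to $\im\iota_{c_i}$. The Dehn twist about $c_i$ is the bending by the image of $c_i$. So $Z$ contains the $\Phi_i$-orbit of each of its points at which this image is generic. Consider the maps
$$\Psi_i(g',s_1,\dots,s_i)=\Phi_i(s_i)\cdots\Phi_1(s_1)[q_{g'}],$$
for $g'$ near $g$ and $s_1,\dots,s_i$ near $1$.

The map $\Psi_0$ takes values in $Z$. Suppose that $\Psi_{i-1}$ does. The conjugacy class of the image of $c_i$ under $\Psi_{i-1}$ is a submersive function of $g'$ at $(g,1,\dots,1)$, hence nearby. So this image is generic for a dense set of parameters. As $Z$ is closed, $\Psi_i$ takes values in $Z$ too. Since $\Psi_m$ is a submersion at $(g,1,\dots,1)$, the interior of $Z$ contains $[q_g]$.

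By Proposition \ref{exist}, this interior contains $[p_g]$ for some rigid $p$ near $q$. It is an invariant open set, so it has $[p]$ in its closure, and therefore meets $\OO_p$. Hence every orbit which is dense in $Z$ meets the invariant open set $\OO_p$, and so lies in it.
\end{proof}

\subsection{The action of a subsurface of genus two}

Split $M$ along a separating curve into a copy of $S_2$ containing the handle $(a,b)$, and a surface whose fundamental group has rank $j=-\chi(M)-2\ge2$. Then
$$\Hom(\pi,G)=\{(\alpha,\beta)\in G^4\times G^j\mid\kappa(\alpha)=R(\beta)\},$$
where $\kappa(a_0,b_0,a,b)=[a_0,b_0][a,b]$ and $R$ is a product of squares or of commutators. The map $\kappa$ is a submersion at $\alpha$ if and only if $\alpha$ fixes no non-zero vector of $\g$.

We call $\beta$ {\it good} if $\beta\in D_j$ and $R(\beta)$ is a regular value of $\kappa$. Since $R$ is analytic and surjective, Sard's theorem shows that almost every $\beta$ is good. We use the following result.

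\begin{thm}[{\cite[Theorem 3.1 and (A.2)]{px}}]\label{PX}
For every $z\in G$, the fiber $\kappa^{-1}(z)$ is connected, and the mapping class group of $S_2$ acts ergodically on it for the Lebesgue class.
\end{thm}

\begin{proposition}\label{full}
All the sets $\OO_p$ coincide, and they have full measure in $\X^\circ(M)$.
\end{proposition}

\begin{proof}
Let $Y\subset\Hom(\pi,G)$ be the open set where $\beta\in D_j$ and $\kappa$ is a submersion at $\alpha$. The projection $Y\to D_j$ is a submersion. Let $Y_p\subset Y$ be the preimage of $\OO_p$, and $B_p\subset D_j$ its projection, which is open.

The sets $B_p$ cover $D_j$. Indeed, given $\beta\in D_j$, choose a maximal torus $T$ containing $R(\beta)$, and let $a_0$ represent a Coxeter element of its Weyl group. Then $a_0$ fixes no non-zero vector in the Lie algebra of $T$. So $R(\beta)=[a_0,b_0]$ for some $b_0\in T$. For $g\in T$ regular, the point $((a_0,b_0,1,g),\beta)$ lies in $Y$, and it lies in some $Y_p$ by Lemma \ref{pinched}.

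If $\beta\in B_p$ is good, then $Y_p$ meets the fiber over $\beta$ in a non-empty invariant open set, which has full measure by Theorem \ref{PX}. Hence $\OO_p=\OO_{p'}$ whenever $B_p$ meets $B_{p'}$. Since $D_j$ is connected, $B_p=D_j$ for some $p$. By Fubini's theorem, $Y_p$ has full measure in $Y$.

It remains to see that $Y$ has full measure in the manifold of representations with dense image. The map $\kappa(\alpha)R(\beta)^{-1}$ is a submersion along this manifold. Restrict the Haar measure of $G^{4+j}$ to the preimage of a small ball about $1$, and divide by the volume of the ball. In the limit we obtain a smooth positive measure $\mu$ on the manifold, which is the measure of \cite[Section 3]{palesi}.

The image of Haar measure under $\kappa$ has density $\sum_\lambda(\dim\lambda)^{-3}\chi_\lambda$, where the sum runs over the irreducible characters. This density is bounded by $C_0=\sum_\lambda(\dim\lambda)^{-2}<\infty$. Integrating first over $\alpha$ gives $\mu\{\beta\in J\}\le C_0\vol(J)$ for open sets $J\subset G^j$, and hence for Borel sets. So $\beta$ is good $\mu$-almost everywhere, and $Y$ has full measure.

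Thus $\OO_p$ has full measure. Every $\OO_{p'}$ meets it, and so equals it.
\end{proof}

\subsection{Conclusion}\label{concl-all}

Every orbit in $\OO_p$ is dense in $\OO_p$, hence in $\X^\circ(M)$. Conversely, a dense orbit meets $\OO_p$. So $\D(M)=\OO_p$. This set is open and has full measure, and Proposition \ref{near} gives the estimate (\ref{rate}).

The handle $(a,b)$ was arbitrary. By Lemma \ref{pinched}, every representation which has dense image and kills a handle therefore lies in the open invariant set $\D(M)$. So does every point whose orbit closure contains such a representation. The converse is clear, and Theorem \ref{all} is proved. \qed

To obtain Remark \ref{curves}, apply (\ref{rate}) to the compact family of targets $[q_g]$, which send $b$ to $g$. A mapping class $\varphi$ multiplies the length of the simple curve $b$ by at most $e^{O(|\varphi|)}$.

\section{Surfaces of large genus}\label{genus}

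We say that a compact Lie group $K$, not necessarily connected, has the {\it handle property in genus $g$} if the orbit closure of every representation $\pi_1(S_g)\to K$ contains a representation which kills $(a_1,b_1)$. The property then holds in every larger genus. We will show that every compact Lie group has it in some genus.

\subsection{Small handles}

The following pigeonhole argument is adapted from Dunfield and Thurston \cite{dt}.

\begin{lemma}\label{pigeon}
Let $K$ be a compact Lie group and $s>0$. If $g$ is large enough, every orbit in $\Hom(\pi_1(S_g),K)$ contains a representation sending $a_1$ and $b_1$ to within $s$ of $1$.
\end{lemma}

\begin{proof}
Let $s'>0$. In a large enough block, two of the products $a_1\cdots a_i$ have $s'$-close images. So the image of some curve $a_{i+1}\cdots a_{i'}$ is $s'$-close to $1$. This curve is simple and non-separating, so after a change of coordinates it is conjugate to $a_1$.

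Choose $m$ such that any $m$ points of $K$ include two at distance less than $s/2$. Working in $m$ blocks and exchanging handles, we can make the images of $a_1,\dots,a_m$ all $s'$-close to $1$. Two generators $b_i$, $b_{i'}$ with $i<i'\le m$ then have $s/2$-close images. Inside the first $m$ handles, slide the handle $(a_{i'},b_{i'})$ along $b_i^{-1}$. Only finitely many slides, depending on $m$, can occur here. So by (\ref{slide}) the new image of $b_{i'}$ is within $s/2+O(s')$ of $1$. It remains to take $s'$ small and to exchange handles.
\end{proof}

\subsection{Leaving the proper subgroups}

Let $K$ be compact and connected with simple Lie algebra. Let $K_i$ and $V$ be as in Lemma \ref{subgroups}, and put $k=\dim V$. Let $\Sigma$ be as in Section \ref{slides}, with standard generators $x_1,\dots,x_n$. We identify a cocycle $\pi_1(\Sigma)\to V$ with its values on the generators, which form a vector of $V^n$. For a representation $\rho$ in $K$, let
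$$\partial_\rho:V\to V^n,\quad v\mapsto(\rho(x_i)v-v)_i,\qquad\delta(\rho)=\det(\partial_\rho^*\partial_\rho)^{1/2}.$$
The function $\delta$ is continuous, semialgebraic and invariant under conjugation. It is positive exactly when $\rho$ has dense image.

\begin{lemma}\label{repel}
Assume that all the $K_i$ have the handle property in genus $g_0$, and that the standard system of $\Sigma$ has at least $(k+1)(g_0+1)$ handles. Then there are $\delta_0>0$ and a finite set $F$ of geometric automorphisms such that, whenever $0<\delta(\rho)<\delta_0$, some $f\in F$ satisfies $\delta(\rho\circ f)\ge2\delta(\rho)$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence $\rho_m\to\rho$, with $\delta(\rho_m)>0$ and $\delta(\rho)=0$, such that each geometric $f$ satisfies $\delta(\rho_m\circ f)<2\delta(\rho_m)$ for large $m$. We may assume that the spaces $\im\partial_{\rho_m}$ converge to a $k$-dimensional space $B$ of cocycles for $\rho$. The ratio $\delta(\rho_m\circ f)/\delta(\rho_m)$ is the $k$-dimensional Jacobian of $f^*:u\mapsto u\circ f$ on $\im\partial_{\rho_m}$. Hence
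\begin{equation}\label{jac}
\text{every geometric $f$ has Jacobian at most $2$ on $B$.}
\end{equation}

Choose a set $I$ of at most $k$ standard generators such that restriction to $I$ is injective on $B$. Say that a linear map $B\to V^n$ is {\it admissible} if it preserves the values on $I$ and has Jacobian at most $2$. The first condition bounds all the singular values from below, and the second then bounds them from above. So admissible maps are injective and uniformly bounded.

There is a block of $g_0$ handles containing no element of $I$, and the image of $\rho$ lies in a conjugate of some $K_i$. So there are automorphisms $f_l$ supported in this block such that $\rho\circ f_l\to\rho'$, where $\rho'$ kills a standard handle $(a,b)$ of the block. The maps $f_l^*|_B$ are admissible. A subsequence converges to an admissible map $L$ from $B$ to the cocycles of $\rho'$. By (\ref{jac}), $f^*L$ has Jacobian at most $2$ for every geometric $f$.

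Let $u\in L(B)$. If $f$ is a power of the Dehn twist about $a$, then $f^*L$ is admissible. So $u(ba^i)=u(b)+i\,u(a)$ is bounded in $i$, and $u(a)=0$. In the same way $u(b)=0$. Thus $\rho'$ and all the cocycles in $L(B)$ factor through $\pi_0$.

By (\ref{slide}), the maps $\sigma_w^*L$ are now admissible as well. So $u(b_w)=u(w)$ is bounded on $\pi_0^+$. Hence $u$ is bounded on $\pi_0$, and is a coboundary. Therefore $L(B)\subset\im\partial_{\rho'}$. But the image of $\rho'$ lies in a conjugate of $K_i$, so $\im\partial_{\rho'}$ has dimension less than $k$. This contradicts the injectivity of $L$.
\end{proof}

\subsection{Killing a handle}

\begin{proposition}\label{handle}
Every compact Lie group has the handle property in some genus.
\end{proposition}

\begin{proof}
For finite groups this is Lemma \ref{pigeon}. The circle has the property in genus two. Indeed, Dehn twists in each handle perform the Euclidean algorithm, which kills $a_1$ and $a_2$ in the limit. Handle slides then perform it on $(b_1,b_2)$.

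The property passes to extensions. Suppose that a closed normal subgroup $N$ of $K$ has it in genus $g'$, and that $K/N$ has it in genus $g''$. Working in $g'$ blocks of genus $g''$ and passing to a limit, we obtain $g'$ handles with image in $N$. We gather them in one block by exchanging handles, and apply the property of $N$.

By induction on the dimension, it remains to treat a connected group $K$ with simple Lie algebra, assuming the property for the subgroups $K_i$ in some genus $g_0$. Put $h=(k+1)(g_0+1)$, and let $\delta$ and $\delta_0$ be given by Lemma \ref{repel} for $S_h$. Write a representation of $\pi_1(S_{h+1})$ whose last handle $(a,b)$ has image near $1$ as $(\alpha,z)$, where $\alpha\in K^{2h}$ and $z\in\kk^2$ consists of the logarithms of the images of $a$ and $b$.

We claim that there is $s>0$ such that, if $\delta(\alpha)\ge\delta_0$ and $|z|\le s$, then the orbit closure of $(\alpha,z)$ contains a point $(\alpha',0)$.

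Consider the group generated by the twists $t_w$ and by their analogues for the curve $b$. It fixes every point $(\alpha,0)$. If $\delta(\alpha)>0$, then by Lemmas \ref{shear} and \ref{sums} its derivatives at $(\alpha,0)$, acting on the normal coordinate $z=(z_1,z_2)$, approximate all the maps
$$(z_1,z_2)\mapsto(z_1,z_2+Qz_1),\qquad(z_1,z_2)\mapsto(z_1+Qz_2,z_2),\qquad Q\in\Sym(\kk).$$
These maps generate a group which is transitive on $\kk^2\setminus\{0\}$. So every unit vector $z$ is sent by some derivative to a vector of norm less than $1/3$. By compactness, finitely many elements suffice for all unit $z$ and all $\alpha$ with $\delta(\alpha)\ge\delta_0/2$. By Taylor's formula, for such $\alpha$ and for $|z|\le s$ with $s$ small, one of these elements sends $(\alpha,z)$ to a point $(\alpha',z')$ with
$$|z'|\le|z|/2,\qquad\|\alpha'-\alpha\|\le C|z|,$$
where $C$ does not depend on $s$. Take $s$ so small that $\delta\ge\delta_0/2$ on the $2Cs$-neighborhood of $\{\delta\ge\delta_0\}$. Then the step can be repeated indefinitely, and the claim follows.

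Now take a surface formed of a block of genus $h$, followed by a block large enough for Lemma \ref{pigeon} to give a handle with $|z|\le s$. If the image of the first block is not dense, we apply the handle property of some $K_i$. If it is dense, Lemma \ref{repel} brings it into $\{\delta\ge\delta_0\}$. Lemma \ref{pigeon} then makes the next handle small, and the claim applies.
\end{proof}

\subsection{Conclusion}

We now prove Theorem \ref{large}. Take $K=G$. Choose $g_0$ such that $G$ and all the $K_i$ have the handle property in genus $g_0$. Choose $\chi_0(G)\le-4$ such that a standard system of $M$ has at least $(k+1)(g_0+1)$ handles whenever $\chi(M)\le\chi_0(G)$.

Let $\rho$ have dense image. Some set of at most $k$ standard generators fixes no non-zero vector of $V$, and so its image generates a dense subgroup. Apply the handle property of $G$ in a block containing none of these generators. We find in the orbit closure a representation which kills a handle and still has dense image. By Theorem \ref{all}, $\D(M)=\X^\circ(M)$. In particular, (\ref{rate}) holds on the compact set $\K=\{\delta\ge\delta_0\}$, where $\delta_0$ is given by Lemma \ref{repel} for $M$.

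Let $x,y\in\X^\circ(M)$ and $0<\eps\le 1/2$. Below, $c$ and $A$ denote positive constants independent of $x$, $y$ and $\eps$. The \L ojasiewicz inequality gives $\delta(x)\ge c\,\Delta(x)^A$. By Lemma \ref{repel}, some $\psi_1$ of length $O(1+\log(1/\Delta(x)))$ sends $x$ into $\K$.

Next consider the function
$$\eps\longmapsto\inf_{z\in\X^\circ(M)}\ \max_{d(z',z)\le\eps/2}\delta(z').$$
It is positive, because $\X^\circ(M)$ contains a finite $\eps/2$-dense subset. It is also semialgebraic and non-decreasing, so it is at least $c\,\eps^A$. Hence there is $y'$ with $d(y',y)\le\eps/2$ and $\delta(y')\ge c\,\eps^A$. By Lemma \ref{repel}, some $\psi_2$ of length $O(\log(1/\eps))$ sends $y'$ into $\K$. The map $\psi_2^{-1}$ is then $\eps^{-A'}$-Lipschitz, for a constant $A'$.

By (\ref{rate}), some $\psi$ of length $O(\log(1/\eps))$ satisfies
$$d(\psi\psi_1x,\psi_2y')\le\eps^{A'+1}/2.$$
The mapping class $\varphi=\psi_2^{-1}\psi\psi_1$ has the required length and satisfies $d(\varphi x,y)\le\eps$. This proves Theorem \ref{large}. \qed

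\end{document}
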